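\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\st}{{}^*}
\newcommand{\oN}{\overline{N}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\wid}{wid}

\begin{document}

\title[Bounded congruence subgroup property]{A bounded form of the congruence subgroup property when $S$ has positive upper density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an absolutely almost simple simply connected group over a number field $K$ satisfying the Margulis--Platonov conjecture. Let $S$ be a set of valuations of positive upper Dirichlet density that contains the archimedean valuations and no nonarchimedean ones at which $G$ is anisotropic. We prove that every noncentral conjugacy class of the group of $S$-integral points generates a congruence subgroup, and that its width is at most a constant times its width in $G(K)$ (in type $\textsf{A}$, in a fixed subgroup of finite index). The constant does not depend on the class. For a family of groups including all those of types $\textsf{C}_n$, $\textsf{E}_7$, $\textsf{E}_8$, $\textsf{F}_4$ and $\textsf{G}_2$, we deduce unconditionally that all conjugacy classes and all words have finite width.
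\end{abstract}

\maketitle

\section{Main Theorem}

Let $K$ be a number field, with set of valuations $V^K=V^K_\infty\cup V^K_f$, and let $G$ be an absolutely almost simple simply connected $K$-group. The set $\cA$ of $v\in V^K_f$ at which $G$ is anisotropic is finite, and it is empty outside type $\textsf{A}_n$. Fix compact open subgroups $U_v\subset G(K_v)$ for $v\in V^K_f$, equal to $G(\mathcal{O}_v)$ for almost all $v$. Given $S\supset V^K_\infty$ disjoint from $\cA$, let $\A_S$ be the ring of adeles without the components in $S$, and put
$$
U=\prod_{v\notin S}U_v,\qquad \Gamma=G(K)\cap U,\qquad \Delta=G(K)\cap\prod_{v\in\cA}U_v .
$$
The basic example of $\Gamma$ is the group $G(\mathcal{O}(S))$ of $S$-integral points. The group $\Delta$ does not depend on $S$. It has finite index in $G(K)$, and equals $G(K)$ if $\cA=\varnothing$. By a congruence subgroup we mean the intersection of $\Gamma$ with an open subgroup of $U$.

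Serre's conjecture \cite{Se} predicts that for infinite $S$ the congruence kernel $C^S(G)$ is trivial, i.e. that all subgroups of finite index in $\Gamma$ are congruence subgroups. Results in this direction assume the Margulis--Platonov conjecture:

\medskip
\noindent (MP) \emph{Every noncentral normal subgroup of $G(K)$ is open in the topology induced from $\prod_{v\in\cA}G(K_v)$.}
\medskip

\noindent It is known in most cases (see \cite[Ch.~IX]{PlR}, \cite{Gi}), and a general proof is announced in \cite{OA}. Prasad and Rapinchuk proved that $C^S(G)=\{1\}$ for cofinite $S$ \cite{PR1} and for $S$ almost containing a suitable generalized arithmetic progression \cite{PR3}. After further work in \cite{RR}, \cite{RT} and \cite{CW}, Rapinchuk \cite{Ra} proved it when $S\cap\mathrm{Spl}(M/K)$ has positive Dirichlet density. Here $M$ is the smallest extension over which $G$ is an inner form, and $\mathrm{Spl}(M/K)$ is the set of primes that split completely in it.

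These results identify the subgroup generated by a conjugacy class, but give no bound on the number of conjugates needed. For a group $\Lambda$ and $g\in\Lambda$, let $X_\Lambda(g)$ consist of $1$ and the conjugates of $g^{\pm1}$. For $y$ in the normal closure of $g$, let $\|y\|_{\Lambda,g}$ be the least $k$ with $y\in X_\Lambda(g)^k$. The supremum of these numbers is the \emph{width} $\wid_\Lambda(g)$. Avni and Meiri \cite{AM} conjectured, for finite $S$ and in higher rank, a bound on widths that implies the congruence subgroup property. Under GRH, they proved it for many spinor groups in at least $17$ variables. Our main result shows that for the sets $S$ of \cite{Ra}, and for a larger class of sets, widths in $\Gamma$ are governed by the group of rational points.

\begin{thm}\label{T:Main}
Assume that $G$ satisfies {\rm (MP)}, and let $S\supset V^K_\infty$ be disjoint from $\cA$ and of positive upper Dirichlet density. There is a constant $c=c(\Gamma)$ such that the following holds for every noncentral $g\in\Gamma$.

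{\rm (1)} The normal closure $N$ of $g$ in $\Gamma$ is a congruence subgroup. In particular, $C^S(G)=\{1\}$.

{\rm (2)} There is $b(g)<\infty$ such that
$$
\|y\|_{\Delta,g}\leq\|y\|_{\Gamma,g}\leq c\,\|y\|_{\Delta,g}+b(g)\quad\text{for all } y\in N.
$$

{\rm (3)} $\wid_\Delta(g)-c\leq\wid_\Gamma(g)\leq c\cdot\wid_\Delta(g)$.
\end{thm}

Part (1) contains the theorem of \cite{Ra}. The density of $S$ need not exist, and $S$ may be disjoint from $\mathrm{Spl}(M/K)$. The main content, however, is in (2) and (3), which do not follow formally from the triviality of the congruence kernel. We derive them from Theorem \ref{T:NS}, which does not require (MP). It establishes, for our sets $S$ and for all types, the analog of the conjecture on ultrapowers that closes the introduction of \cite{AM}.

To apply (3), one needs to know that widths in $\Delta$ are finite. Call a maximal $K$-torus \emph{admissible} if it is anisotropic and splits over a quadratic extension of $K$.

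\begin{thm}\label{T:Width}
Suppose that $G$ has an admissible torus, or is the spinor group of a quadratic form of dimension $\geq5$. This includes all groups of types $\textsf{A}_1$, $\textsf{B}_n$, $\textsf{C}_n$, $\textsf{E}_7$, $\textsf{E}_8$, $\textsf{F}_4$ and $\textsf{G}_2$. Let $S$ be as in Theorem \ref{T:Main}. Then for every noncentral $g\in\Gamma$ there is $k$ such that $X_\Gamma(g)^k$ is a congruence subgroup. Consequently, every word has finite width in $\Gamma$, and every conjugation-invariant norm on $\Gamma$ is bounded.
\end{thm}

We have not proved that $\wid_\Delta(g)$ is finite for the remaining groups, for instance for $\SL_{1,D}$ with $D$ a division algebra of degree $\geq 3$. By Theorem \ref{T:Main}, this is all that is missing to extend Theorem \ref{T:Width} to them. Our method does not apply to sets of density zero.

The proof of Theorem \ref{T:Main} is completed in \S\ref{S:Proof}. After local preliminaries (\S\ref{S:Loc}), we prove in \S\ref{S:Tori} a version of almost strong approximation that holds for all sufficiently generic tori. In \S\ref{S:Conj} we make the centralizer argument of \cite[\S3]{PR3} and \cite[\S6]{Ra} quantitative. This produces a central extension of an ultrapower of the adele group, whose kernel is shown to be finite in \S\ref{S:NS}. The use of such extensions in questions of width is due to Avni and Meiri \cite{AM}, and the approximation of local commuting pairs by global ones comes from \cite{PR1} and \cite{AM}. At the finitely many bad valuations we use Goldman's twist flows \cite{Go}. Type $\textsf{C}_n$ needs an additional result on quaternion algebras (\S\ref{S:Quat}), which also starts the proof of Theorem \ref{T:Width} in \S\ref{S:Quad}.

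Throughout, $S$ is as in Theorem \ref{T:Main}, $d=\dim G$, and $\fg$ is the Lie algebra of $G$. We write ${}^ab=aba^{-1}$, $[a,b]=aba^{-1}b^{-1}$ and $G_V=\prod_{v\in V}G(K_v)$. The constants $c_0,c_1,\dots$ never depend on $g$. For approximation theorems and the Hasse principle we refer to \cite[Ch.~VI, VII]{PlR}.

\section{On products of conjugacy classes in local groups}\label{S:Loc}

\begin{lemma}\label{L:Loc1}
{\rm (1)} Let $e\in G(K_v)$ be noncentral and let $O$ be a neighborhood of $1$. Then the products $\prod_{i=1}^d{}^{k_i}[e,o_i]$ with $k_i,o_i\in O$ fill a neighborhood of $1$.

{\rm (2)} There is $c_0$ such that for all $v\in V^K_f\setminus\cA$, every element of $G(K_v)$ is a product of $c_0$ unipotent elements.
\end{lemma}

\begin{proof}
(1): The differential in the $o_i$ at $o_i=1$ has image $\sum\Ad k_i(\Ad e-1)\fg$. This is $\fg$ for suitable $k_i$, because $\fg$ is irreducible.

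(2): If $G$ is $K_v$-quasi-split, the Bruhat decomposition and the usual identities in $\SL_2$ and $\mathrm{SU}_3$ give a bound depending only on the type. For each of the finitely many other $v$, the group $G(K_v)$ is generated by unipotents \cite[\S7.2]{PlR}. Products of boundedly many unipotents cover a neighborhood of $1$ by (1), hence any given compact set. They also cover a cocompact subgroup of a maximal split torus. Now use the Cartan decomposition.
\end{proof}

\begin{lemma}\label{L:Loc2}
There is $c_1\geq d$ with the following property. Let $v\in V^K_f$, let $g\in U_v$ be noncentral, and set $Y_v=\{{}^ag\cdot{}^bg^{-1}\mid a,b\in U_v\}$. Then $J_v(g):=Y_v^{c_1}$ is an open normal subgroup of $U_v$ containing $g^{c_1}$. For a fixed noncentral $g\in G(K)$, we have $J_v(g)=U_v$ for almost all $v$.
\end{lemma}

\begin{proof}
Let $\fp$ be the maximal ideal of $\mathcal{O}_v$ and $Z$ the center of $U_v$. Choose a $U_v$-stable lattice $\Lambda\subset\fg(K_v)$, equal to $\fg(\mathcal{O}_v)$ for almost all $v$, and so small that the sets $U_v(l)=\exp(\fp^l\Lambda)$, $l\geq1$, are subgroups of $U_v(0):=U_v$. Let $l$ be maximal with $g\in ZU_v(l)$. Then $Y_v\subset U_v(l)$. We claim that $Y_v^d$ contains an open subgroup and has relative measure at least $\eta$ in $U_v(l)$, for some $\eta>0$ independent of $v$ and $g$.

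If $l=0$, consider the map $(k_i,o_i)\mapsto\prod_{i=1}^d{}^{k_i}[g,o_i]$ on $U_v^{2d}$. If $l>0$, write $g\in Z\exp(t\xi)$, with $t$ generating $\fp^l$ and $\xi\in\Lambda\setminus\fp\Lambda$, and consider instead
$$
(k_i,o_i)\mapsto t^{-1}\log\prod_{i=1}^d{}^{k_i}[\exp(t\xi),o_i].
$$
This extends analytically to $t=0$, where it equals $\sum\Ad k_i(1-\Ad o_i)\xi$. The parameters $g$, respectively $(t,\xi)$, range over compact sets. For each value of the parameters the map is a submersion in the $o_i$ at $o_i=1$, for suitable $k_i$. Hence $Y_v^d\supset U_v(l+e_v)$ with $e_v$ independent of $g$. This proves the claim for any one $v$.

For almost all $v$ the adjoint representation of the finite group $G(\mathcal{O}_v/\fp)$ is irreducible, and the same calculation works modulo $\fp$. Hensel's lemma then gives $e_v=1$. Moreover, the reduced map is a dominant morphism of bounded degree from $G^{2d}$ to $G$ or to $\fg$. By the Lang--Weil estimates, its values fill a fixed positive proportion of $U_v(l)/U_v(l+1)$. The claim follows.

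A symmetric set of measure $\geq\eta$ containing $1$ generates, in $\lceil3/\eta\rceil$ steps, a subgroup of index $\leq1/\eta$. Since $g^{|Z|}\in U_v(l)$, we obtain $c_1$. Finally, a fixed $g\in G(K)$ has $l=0$ for almost all $v$, and the group $U_v/U_v(1)$ is quasi-simple for almost all $v$.
\end{proof}

\begin{cor}\label{C:Dense}
{\rm (1)} Let $g\in\Gamma$ be noncentral, let $N$ be its normal closure, and put $J=\prod_{v\notin S}J_v(g)$. The closure $\oN$ of $N$ in $U$ is open, $[\oN:J]\leq c_1$, and $X_\Gamma(g)^{3c_1}$ is dense in $\oN$.

{\rm (2)} There is $c_2$ such that for every infinite $S'\supset V^K_\infty$ and every noncentral $e\in\Delta$, the closure of $X_\Delta(e)^{c_2}$ in $G(\A_{S'})$ is a neighborhood of $1$ containing $G(\A_{S'\cup\cA})$.
\end{cor}

\begin{proof}
(1): By strong approximation, the closure of $X_\Gamma(g)^{2c_1}$ contains $J$, and $g$ is central in $U/J$.

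(2): Similarly, the closure of $X_\Delta(e)^{2c_1}$ contains an open subgroup and is invariant under conjugation by $G(\A_{S'\cup\cA})$. Every unipotent element of $G(K_v)$ has conjugates arbitrarily close to $1$, so Lemma \ref{L:Loc1}(2) applies.
\end{proof}

\section{On almost strong approximation in generic tori}\label{S:Tori}

In \cite{Ra}, almost strong approximation is obtained for at least one of several independent tori. We need it for all tori satisfying suitable open conditions. Recall that for a maximal $K_v$-torus $T$, the map $(k,t)\mapsto{}^kt$ from $G(K_v)\times T^{\rm reg}(K_v)$ to $G(K_v)$ is open.

\begin{prop}\label{P:Tori}
There is $m\geq1$ with the following property. For every finite $V\subset V^K$ there are a finite $V'\subset V^K_f\setminus V$ and an open set $\Omega\subset G_{V'}$, having $1$ in its closure, such that each $h\in G(K)\cap\Omega$ is regular semisimple and $T=Z_G(h)^\circ$ satisfies
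$$
[T(\A_S):\overline{T(K)}]\leq m .
$$
\end{prop}

\begin{proof}
Let $\delta$ be the upper density of $S$, and $w$ the order of the Weyl group $W$. Write $\Gal_L$ for the absolute Galois group of a field $L$. Take a sequence $s_j\to1+0$ along which the ratio defining the density of $S$ tends to $\delta$. Pass to a subsequence along which the intersection of $S$ with every Chebotarev set has a density. These densities define a conjugation-invariant measure $\nu$ on $\Gal_K$ of mass $\delta$. By Chebotarev's theorem, $\nu$ has a density function $0\leq\varphi\leq1$ with respect to the Haar measure. Choose a finite Galois extension $L/K$ splitting $G$, and a function $\varphi_0$ on $\Gal(L/K)$, with $\|\varphi-\varphi_0\|_1\leq\delta/(4w)$.

Let $V'$ consist of valuations outside $V$ that split completely in $L$, one for each conjugacy class of $W$. By \cite[Theorem 3.1]{PR2} (also stated as \cite[Theorem 5.1]{Ra}), there are maximal $K_v$-tori $T_v$, $v\in V'$, with the following property. If a maximal $K$-torus $T$ is $G(K_v)$-conjugate to $T_v$ for all $v\in V'$, then the image of $\Gal_L$ in the automorphism group of the character lattice $X(T)$ is $W$. Let $\Omega$ be the set of conjugates of elements of $\prod T_v^{\rm reg}(K_v)$, and let $T$ come from $h\in G(K)\cap\Omega$. Denote its splitting field by $P$.

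The stabilizer $Y\subset\Gal_K$ of a system of positive roots meets each coset of $\Gal_L$ in proportion $1/w$. Therefore $\nu(Y)\geq\delta/(2w)$. It follows that the average of $\varphi$ over some coset $\Gal_P\tau_0\subset Y$ is at least $\delta/2$. The element $\tau_0$ fixes the coroot $\lambda$ of the highest root. As $G$ is simply connected, the $W$-orbit of $\lambda$ spans the cocharacter lattice.

Put $A=X(T)\otimes\mathbb{Q}/\mathbb{Z}$. Since $T$ is anisotropic, $T(\A_S)/\overline{T(K)}$ is profinite. By local and global Tate--Nakayama duality \cite[Ch.~I, \S\S2, 4]{Mi}, each of its characters comes from the group
$$
B=\{x\in H^1(K,A)=H^2(K,X(T))\mid x_v=0\text{ for all }v\in S\cap V^K_f\}.
$$
Let $B_0$ be a finite subgroup of this torsion group, and choose cocycles representing its elements. Let $\tau\tau_0$, with $\tau\in\Gal_P$, be a Frobenius element at some $v\in S$ at which $P$ and these cocycles are unramified. Then $x(\tau\tau_0)\in(\tau_0-1)A$, so
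$$
\lambda(x(\tau))=-\lambda(x(\tau_0))\quad\text{for all }x\in B_0 .
$$
Thus the restriction of $\nu$ to $\Gal_P\tau_0$ is supported on one coset of the common kernel of the characters $\lambda\circ x|_{\Gal_P}$. Hence there are at most $2/\delta$ such characters. The homomorphism $x|_{\Gal_P}$ is $\Gal_K$-equivariant, so it is determined by its composite with $\lambda$. By inflation and restriction,
$$
|B_0|\leq(2/\delta)\cdot|H^2(\Gal(P/K),X(T))|.
$$
The last factor is bounded in terms of the root system.
\end{proof}

\section{Conjugation by rational elements}\label{S:Conj}

\begin{prop}\label{P:Conj}
There is $c_3$ with the following property. For every noncentral $g\in\Gamma$ and every $x\in\Delta$ there is an open subgroup $O\subset U$ such that for each $u\in\Gamma\cap O$ we have
$$
{}^xu\in{}^\gamma u\cdot X_\Gamma(g)^{c_3}\quad\text{for some }\gamma\in\Gamma .
$$
\end{prop}

\begin{proof}
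Put $X=X_\Gamma(g)$ and $n=m!$. If the conclusion holds for $x_1$ and $x_2$ with certain exponents, then it holds for $x_1x_2$ with their sum. Unipotent elements are $n$-th powers. So by Lemma \ref{L:Loc1}(2) and strong approximation, $x\in\Gamma z_1^n\cdots z_{c_0}^n$ with semisimple $z_i\in\Delta$. We may therefore assume that $x=z^n$, with $z$ in a maximal $K$-torus $T_0$.

Put $\Gamma_x=\Gamma\cap x^{-1}\Gamma x$. Taking commutators of $g$ with elements of a small congruence subgroup, we find noncentral elements $a\in X^2\cap\Gamma_x$ and $a'\in x^{-1}X^2x\cap\Gamma_x$. After conjugating $a'$ in the Zariski-dense group $\Gamma_x$, we may assume that $e=[a,a']$ is noncentral. It lies in both $X^4$ and $x^{-1}X^4x$, so
$$
Z:=X_{\Gamma_x}(e)^{2c_1}\subset X^{8c_1}\cap x^{-1}X^{8c_1}x .
$$
Let $V=\{v\notin S\mid x\notin U_v\}$. By \S\ref{S:Loc} and strong approximation, there are an open subgroup $O_V\subset\prod_{v\in V}U_v$ and a finite set $V_1\supset V$ such that, for every finite $V'\subset V^K_f\setminus V_1$, the closure of $Z$ in $G_{V\cup V'}$ contains $O_V\times\prod_{v\in V'}U_v$. Let $O$ be the preimage of $O_V$ in $U$.

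Given $u\in\Gamma\cap O$, take $V'$ and $\Omega$ from Proposition \ref{P:Tori}, with $V'$ avoiding $V_1$ and all $v$ for which $u\notin U_v$. We can then find $b\in Z$ such that $h=ub$ lies in $\Omega$ and
$$
h\in{}^{k_v}T_0^{\rm reg}(K_v)\ \text{ with }\ k_v\in U_v\cap x^{-1}U_vx\qquad(v\in V).
$$
Let $T=Z_G(h)^\circ$. Consider the adele with components ${}^{k_v}x$ for $v\in V$ and $1$ elsewhere. It belongs to the open set $Ux$. It is also an $n$-th power in $T(\A_S)$, so it lies in $\overline{T(K)}$. Hence $\gamma^{-1}x\in T(K)$ for some $\gamma\in\Gamma$. Then ${}^xh={}^\gamma h$, and
$$
{}^xu={}^\gamma u\cdot{}^\gamma b\cdot{}^xb^{-1}\in{}^\gamma u\cdot X^{16c_1}. \qedhere
$$
\end{proof}

\begin{cor}\label{C:CSP}
If {\rm (MP)} holds, then $C^S(G)=\{1\}$.
\end{cor}

\begin{proof}
The assertion does not depend on the $U_v$, so we may assume that $\Delta=G(K)$. Let $\widehat G$ be the $S$-arithmetic completion of $G(K)$, let $C=C^S(G)$, and let $\widehat N$ be the closure in $\widehat G$ of a normal subgroup $N\subset\Gamma$ of finite index. Proposition \ref{P:Conj}, applied to some $g\in N$, shows that $G(K)$ normalizes $C\cap\widehat N$. So $\widehat G/(C\cap\widehat N)$ is an extension of $G(\A_S)$ by a finite group.

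The centralizer of this finite group has finite index, so its image contains $G(K_v)$ for all $v\notin S\cup\cA$. Under (MP), this condition implies that the extension is central \cite[Proposition 2.5]{PR3}. As $N$ is arbitrary, $C$ is central. It is therefore dual to the metaplectic kernel, which is trivial for infinite $S$ (\cite{PR1}; see \cite[\S1]{PR3}).
\end{proof}

\section{On normal subgroups of quaternion groups}\label{S:Quat}

Fix a nonprincipal ultrafilter on $\mathbb{N}$. Write $\st Y$ for the ultrapower of $Y$, and put $F=\st K$. Ultraproducts of objects are called \emph{internal}, ultraproducts of finite sets \emph{hyperfinite}, and elements of $Y\subset\st Y$ \emph{standard}. By \L o\'s's theorem, the results above and the theorems of number theory apply to internal objects. We also use \emph{saturation}: countably many internal sets with the finite intersection property have a common point. Products over hyperfinite sets are internal products, and the internal open sets form a base for each topology. On the other hand, subgroups and normal closures are understood in the abstract sense, so they involve only finite products.

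The next statement is a bounded form of Margulis's theorem that (MP) holds in type $\textsf{A}_1$. The use of traces goes back to Kneser (cf. \cite[Ch.~IX]{PlR}).

\begin{prop}\label{P:Quat}
Let $D$ be a quaternion algebra over $F$, let $\cR$ be the hyperfinite set of valuations at which it ramifies (including real ones), and let $H=\SL_{1,D}$. Every noncentral normal subgroup $N$ of $H(F)$ is open in the topology induced from $H_{\cR}$.
\end{prop}

\begin{proof}
The split case is classical. So let $D$ be a division algebra, and assume, as we may, that $N$ is the normal closure of one element $\lambda$. Put $L=F(\lambda)$. Weak approximation, Lemma \ref{L:Loc1}(1) and the bounded generation of $\SL_2$ by unipotents give an open neighborhood $O=\prod O_v$ of $1$ in $H_\cR$ such that
\begin{equation}\label{E:WA}
\text{the closure of $N$ in $H_\cR\times H_V$ contains $O\times H_V$}
\end{equation}
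for each hyperfinite $V$ disjoint from $\cR$.

\smallskip
\emph{Step 1: $N$ contains the $D^\times$-conjugacy class of a noncentral element $\mu$.} For nonarchimedean $v\in\cR$, choose $x_v\in O_v$ generating a quadratic field not isomorphic to $L_v$. Take a noncentral $\mu\in N$ so close to $1$ that $x_v^{-1}\mu$ and $x_v$ generate isomorphic fields.

Let $a\in D^\times$. By (\ref{E:WA}), there is $x\in N\setminus\{\pm1,\pm\mu\}$, close to the $x_v$, such that $F(x)$ and $F(x^{-1}\mu)$ split at every $v\notin\cR$ at which $\Nrd a$ is not a norm from $L_v$. Let $x'$ be $x$ or $x^{-1}\mu$. The equation
$$
\Nrd(a)\Nrd(l)=\Nrd(t),\qquad l\in L^\times,\ t\in F(x')^\times,
$$
is solvable everywhere locally. Indeed, at nonarchimedean $v\in\cR$ the two norm groups are distinct subgroups of index $2$, and at real $v\in\cR$ all reduced norms are positive. By the Hasse--Minkowski theorem it has a global solution. Since $L^\times H(F)$ normalizes $N$, we get ${}^aN={}^tN\ni x'$. Thus $\mu\in{}^aN$ for all $a$.

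\smallskip
\emph{Step 2.} Let $\tau$ be the trace of $\mu$, and put $\epsilon=\tau^2-4$ and $\kappa(p,q,r)=p^2+q^2+r^2-pqr-4$. If $\kappa(\tau,q,r)\neq0$, then a quaternion algebra contains elements $x,y$ of norm $1$, with $x,y,xy$ of traces $\tau,q,r$, if and only if it is isomorphic to $(\epsilon,\kappa(\tau,q,r))$; cf. \cite[\S3.6]{MR}. For $y\in H(F)$ of trace $s$, put
$$
P_1(r)=\kappa(\tau,\tau,r)=(r-2)(r+2-\tau^2),\qquad P_2(r)=\kappa(\tau,r,s).
$$
The discriminant of $P_2$ is $\epsilon(s^2-4)$.

For $v\in\cR$, take three local conjugates $h_1,h_2,h_3$ of $\mu$ in general position, and let $r_v$ be the trace of $h_1h_2$. If $y$ is close to $h_1h_2h_3$, then
\begin{equation}\label{E:Alg}
(\epsilon,P_1(r_v))\simeq(\epsilon,P_2(r_v))\simeq D_v .
\end{equation}
For $v\notin\cR$, (\ref{E:Alg}) holds for all large $r_v$. Require also that $\epsilon(s^2-4)$ be a nonsquare at an auxiliary $v_0\notin\cR$, and that $P_1P_2$ be separable. All these conditions hold for $y$ in a nonempty open subset of $H_{\cR\cup\{v_0\}}$.

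For such $y$, consider the Ch\^atelet surface $\xi^2-\epsilon\eta^2=P_1(r)P_2(r)$. On its smooth proper model, the rational points are dense in the Brauer--Manin set \cite[Theorem 8.11]{CSS}. Since $P_2$ is irreducible, the Brauer group is generated modulo constants by $(\epsilon,P_1(r))$; see \cite[\S7.1]{Sk}. By (\ref{E:Alg}) and the reciprocity law for $D$, the $r_v$ define a point of the Brauer--Manin set. Approximate it at $\cR$ and at all $v$ where this Brauer class does not vanish identically. We obtain $r\in F\setminus\{\pm2\}$ with $(\epsilon,P_1(r))\simeq(\epsilon,P_2(r))\simeq D$.

By the criterion above and the Skolem--Noether theorem, $y$ is a product of three elements of $H(F)$ of trace $\tau$. So $y\in N$ by Step 1. Thus $N$ is open, hence closed, in the topology induced from $H_{\cR\cup\{v_0\}}$. Now (\ref{E:WA}) gives $N\supset H(F)\cap O$.
\end{proof}

A group $G$ of type $\textsf{C}_n$, $n\geq1$, is the unitary group of a hermitian form $f$ on $D^n$, where $D$ is a quaternion $K$-algebra, possibly split, with its canonical involution. Fix an anisotropic vector $e$. The unitary group of the line $eD$ is a subgroup $H\simeq\SL_{1,D}$ of $G$. Wherever $D$ splits, $H$ is the $\SL_2$ of a long root.

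\begin{cor}\label{C:TypeC}
In this situation, every noncentral normal subgroup $N$ of $G(F)$ contains a noncentral subgroup of $H(F)$ normalized by $H^{\rm ad}(F)$.
\end{cor}

\begin{proof}
We first show that $N\cap H(F)$ is noncentral in $H$, assuming $n\geq2$. Let $r$ be the element $-1$ of $H$. Since $N$ is Zariski-dense, there is $x\in N$ such that $x(eD)=(e+e')D$ with $e'\perp e$ anisotropic. The element $r\cdot{}^xr\in N$ is trivial on $\langle e,e'\rangle^\perp$. In the basis $e,e'$ it is given by a matrix in $\SL_2(F)\setminus\{\pm1\}$.

Choose a quadratic subfield $L\subset D$. Our element lies in the special unitary group of the hermitian plane $e\,\st L+e'\,\st L$, which is an $F$-subgroup of $G$ of type $\textsf{A}_1$. By Proposition \ref{P:Quat}, $N$ contains $\mathrm{diag}(l,l^{-1})$ for some $l\in\st L\setminus\{\pm1\}$ of norm $1$. Its commutators with $H(F)$ lie in $N\cap H(F)$ and are not all central.

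So $N\cap H(F)$ is open for the topology of $H_\cR$. Since $H^{\rm ad}(K_v)$ is compact for $v\in\cR$, the intersection of its conjugates under $H^{\rm ad}(F)$ is open too.
\end{proof}

\section{Finiteness of the nonstandard congruence kernel}\label{S:NS}

\begin{thm}\label{T:NS}
Let $g\in\st\Gamma$ be noncentral. Let $N$ and $\cN$ be its normal closures in $\st\Gamma$ and $\st\Delta$, and let $\oN$ be the closure of $N$ in $\st U$. Then $N$ has finite index in $\cN\cap\oN$.
\end{thm}

The proof occupies this section and does not use (MP). By Corollary \ref{C:Dense}(1), $\oN$ is an internal open subgroup of $\st U$.

\subsection{A central extension}
Put $\cG_1=\st G(\A_{S\cup\cA})$ and $\cG=\cG_1\cdot\st U$. The group $\cG_1$ is perfect by Lemmas \ref{L:Loc1} and \ref{L:Loc2}, since unipotent elements are commutators. The group $\st\Delta$ is dense in $\cG$.

By Proposition \ref{P:Conj}, the subgroups $N\cap O$, with $O$ an open subgroup of $\st U$, are a base at $1$ for a group topology on $\st\Delta$. The inclusion $\st\Delta\to\cG$ extends to the two-sided completions. Let $E$ be the preimage of $\cG$, and $\pi\colon E\to\cG$ the resulting map. On the open subgroup $N$, the new topology is the one induced from $\cG$. So $\pi$ maps the closure of $N$ in $E$, which is open, isomorphically onto $\oN$. Let $s\colon\oN\to E$ be the inverse map. Then $\pi$ is open and surjective with discrete kernel, and
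$$
E=\st\Delta\cdot s(\oN),\qquad \st\Delta\cap s(\oN)=N .
$$

The group $\pi^{-1}(\st U)=\st\Gamma\cdot s(\oN)$ normalizes $s(\oN)$. Hence $[\ker\pi,s(\oN)]\subset\ker\pi\cap s(\oN)=\{1\}$. Let $E_0$ be the normal closure of $s(\oN)$ in $E$. It is open and contains $\cN$, and
$$
C:=E_0\cap\ker\pi
$$
is central in $E_0$. By Corollary \ref{C:Dense}(2), $\pi(E_0)\supset\cG_1$. The map $y\mapsto y\,s(\pi y)^{-1}$ embeds $(\cN\cap\oN)/N$ in $C$, so it suffices to show that $C$ is finite.

Let $P$ be the commutator subgroup of $E_0\cap\pi^{-1}(\cG_1)$. It is normal in $E$ and is a perfect central extension of $\cG_1$. Thus $C_1=C\cap P$ is the image of a canonical map $\theta\colon H_2(\cG_1)\to C$, homology being that of abstract groups. Since $E=P\cdot\pi^{-1}(\st U)$, we have $E_0=P\cdot s(\oN)$. Let $J$ be as in Corollary \ref{C:Dense}(1). An element of $J\cap\cG_1$ is a product of $c_1$ elements ${}^ag\cdot{}^bg^{-1}$ with $a,b\in\st U\cap\cG_1$. Lifting $a$ and $b$ to $P$, we see that $s(J\cap\cG_1)\subset P$. Therefore $[C:C_1]\leq[\oN:J]\leq c_1$.

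For a hyperfinite set $V$ of valuations outside $\st(S\cup\cA)$, put $R=R_V=\prod_{v\in V}K_v$. The group $G(R)$ is perfect. Put $C_V=\theta(H_2(G(R)))$, so that $C_{V\sqcup V'}=C_VC_{V'}$. Any finite subset of $\cG_1$ lies, for large $V$, in the direct product of $G(R_V)$ and a subgroup of $\oN$, and the extension splits over the second factor. Hence $C_1$ is the directed union of the $C_V$. We must bound their orders.

\subsection{Symbols and reciprocity}
Suppose that $G$ is quasi-split at all $v\in V$. For each $v\in V$ take a maximal torus in a Borel subgroup, and let $\phi\colon\SL_2\to G$ be the $R$-homomorphism attached to the highest root $\alpha$. For $a,b\in R^\times$, let $\tilde h$ be a lift of $\mathrm{diag}(b,b^{-1})$ to the universal central extension of $\SL_2(R)$, and put
$$
\{a,b\}={}^{\mathrm{diag}(a,1)}\tilde h\cdot\tilde h^{-1}\in H_2(\SL_2(R)).
$$

\begin{lemma}\label{L:Symb}
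The group $\mathrm{PGL}_2(R)$ acts trivially on $H_2(\SL_2(R))$. The symbols $\{a,b\}$ are bimultiplicative and skew-symmetric, they satisfy $\{a,-a\}=1$, and their images under $\phi$ generate $H_2(G(R))$.
\end{lemma}

\begin{proof}
Consider first a field $k$ that is an ultraproduct of the $K_v$. Quadratic forms of dimension $5$ over $k$ are isotropic, so $I^3(k)=0$. Hence $H_2(\SL_2(k))=K_2(k)$ with trivial action of $\mathrm{PGL}_2(k)$ \cite[\S6]{Su}, and $\{a,b\}$ is the Steinberg symbol up to inversion. By Deodhar's theorem \cite[\S2]{De}, the map $H_2(\SL_2(k))\to H_2(G(k))$ is onto for quasi-split $G$.

The residue fields of $R$ are such fields. They are the direct limits of the rings $R_{V'}$ along ultrafilters of internal subsets $V'\subset V$. The functor $H_2$ commutes with direct limits and with finite products of perfect groups. So each required identity or expression holds on all members of a finite internal partition of $V$, and hence over $R$.
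\end{proof}

We consider two kinds of pairs $(H,H^\flat)$. The first is $H=H^\flat=G$. The second occurs only in type $\textsf{C}_n$, $n\geq1$: here $H$ is as in Corollary \ref{C:TypeC} and $H^\flat=H^{\rm ad}$. In both cases $\cN$ contains a noncentral subgroup $\cM\subset H(F)$ normalized by $H^\flat(F)$. Indeed, $\cN$ has finitely many conjugates in $G(F)$, and taking commutators shows that their intersection is Zariski-dense. For the second kind, apply Corollary \ref{C:TypeC} to this intersection.

Choose $m$ so that Proposition \ref{P:Tori} holds for each $H$. The bound then holds also for the image $T^\flat$ of $T$ in $H^\flat$, since $T^\flat\simeq T$ in rank one.

Let $H$ be isotropic at all $v\in V$, and let $T=(T_v)_{v\in V}$ be an internal family of maximal tori of $H$. For $t\in T^\flat(R)$ and $h\in T(R)$, put
$$
\langle t,h\rangle=\theta({}^t\tilde h\cdot\tilde h^{-1})\in C_V,
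$$
where $\tilde h$ is a lift to the universal central extension of $H(R)$. As $H^\flat(R)$ acts trivially on $H_2(H(R))$, this is well defined and multiplicative in $t$. For the first kind of pair, it is the commutator of lifts of $t$ and $h$ to $E_0$.

\begin{prop}\label{P:Rec}
For each $h\in T(R)$, the group $\langle T^\flat(R),h\rangle$ has order at most $m$.
\end{prop}

\begin{proof}
Regard points over $R$ as adeles. Write $h=\prod[a_i,b_i]$ in $H(R)$, where the last $\dim H$ pairs are $(1,1)$. Then $\langle t,h\rangle$ is obtained by lifting to $E_0$ the entries of the relation
\begin{equation}\label{E:Rel}
\prod[{}^ta_i,{}^tb_i]\cdot\Big(\prod[a_i,b_i]\Big)^{-1}=1 .
\end{equation}
Since $\pi$ is open and $C$ is discrete, the resulting element of $C$ is a locally constant function on relations of this shape. It is trivial if all the entries lie in $\cN$, because $\cN\subset E_0$.

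Let $t_0,\dots,t_m\in T^\flat(R)$. Take $V'$ and $\Omega$ from Proposition \ref{P:Tori} for $H$, with $V'$ disjoint from $V$. By Lemma \ref{L:Loc1}(1), small changes of the last pairs move $\prod[a_i,b_i]$ over a neighborhood of $(h,1)$ in $H_V\times H_{V'}$. Apply Corollary \ref{C:Dense}(2) to $H$ and $S'=S\setminus V'$. We find $a_i',b_i'\in\cM$, arbitrarily close to $a_i,b_i$, such that $h'=\prod[a'_i,b'_i]$ lies in $\Omega$ and in ${}^kT^{\rm reg}(R)$, where $k\in H(R)$ is arbitrarily close to $1$.

Let $T'\subset H^\flat$ be the maximal torus centralizing $h'$. The $m+1$ elements ${}^kt_j$ are adelic points of $T'$, so two of them agree modulo the closure of $T'(F)$. Thus for some $p\neq q$, the element $t=t_p^{-1}t_q$ is close to some $t'\in T'(F)$. The relation (\ref{E:Rel}) for $t',a_i',b_i'$ has all its entries in $\cM$. If the approximations are close enough for each of the finitely many pairs $(p,q)$, we conclude that $\langle t,h\rangle=1$.
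\end{proof}

Put $n=2\cdot m!$. Let $V_0\subset V^K_f$ be the finite set of valuations that divide $n$ or at which one of the groups $H$ is not unramified. (A group is unramified if it is quasi-split and splits over an unramified extension.)

\subsection{Valuations outside $V_0$}
We claim that $|C_V|\leq m^2$ if $V\cap V_0=\varnothing$. Use the second kind of pair in type $\textsf{C}_n$, and the first kind otherwise. Let $T$ be the family of tori of $H$ used to define $\phi$. By this choice, $\alpha$ is a primitive character of $T^\flat$. Its kernel is then an unramified torus, so $\alpha(T^\flat(R))$ contains $\prod_{v\in V}\mathcal{O}_v^\times$ by Lang's theorem and Hensel's lemma. It also contains all squares.

Put $c(a,b)=\theta(\phi\{a,b\})$. Then $c(\alpha(t),b)=\langle t,\alpha^\vee(b)\rangle$. So $c(a,b)^n=1$ for all $a,b$, by Proposition \ref{P:Rec}. Let $\varpi\in R^\times$ be a family of uniformizers, and $\zeta$ a family of units generating the multiplicative groups of the residue fields. For internal $V'\subset V$, write $a_{V'}$ for the element equal to $a$ on $V'$ and to $1$ elsewhere. The elements $\varpi_{V'}$ and $\zeta_{V'}$ generate $R^\times/R^{\times n}$, and $c(a_{V'},b_{V''})=c(a_{V'\cap V''},b)$. By Lemma \ref{L:Symb}, $C_V$ is therefore generated by the elements
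$$
c(\zeta_{V'},\zeta),\qquad c(\zeta_{V'},\varpi),\qquad c(\varpi_{V'},\varpi)=c((-1)_{V'},\varpi).
$$
They lie in the two groups $\langle T^\flat(R),\alpha^\vee(\zeta)\rangle$ and $\langle T^\flat(R),\alpha^\vee(\varpi)\rangle$, which proves the claim.

\subsection{Valuations in $V_0$}
It remains to show that $C_V$ is finite when $V$ consists of one standard valuation $v$, so that $R=\st K_v$. Let $\tilde G\subset P$ be the perfect central extension of $G(R)$ with kernel $C_V$. By Proposition \ref{P:Rec},
\begin{equation}\label{E:Comm}
\text{if $x$ and $z$ lie in a common torus, then lifts of $x$ and $z^n$ commute.}
\end{equation}

\begin{lemma}\label{L:Surf}
For each $k\geq2$ there is an open subgroup $O\subset G(K_v)$ such that every relation $\prod_{i=1}^k[x_i,y_i]=1$ with entries in $\st O$ lifts to a relation in $\tilde G$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the fundamental group of the closed oriented surface of genus $k+2$, with standard generators $a_i,b_i$. The \emph{value} of a homomorphism $\Pi\to G(R)$ is the image of the fundamental class in $C_V$. It is computed by lifting the defining relation, in any system of standard generators.

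Define $\rho\colon\Pi\to G(K_v)$ by sending $a_{k+1},a_{k+2}$ to generators of a Zariski-dense subgroup, and all other generators to $1$. Its value is trivial. It suffices to find a neighborhood $\mathcal{U}$ of $\rho$ in $\mathrm{Hom}(\Pi,G(K_v))$ such that the value is constant on $\st\mathcal{U}$. By duality $H^2(\Pi,\fg)=0$, so $\rho$ is a smooth point with tangent space $Z^1(\Pi,\fg)$.

Let $\gamma$ be a nonseparating simple closed curve with $\rho(\gamma)$ regular semisimple. Choose standard generators whose first pair is $(\gamma,\gamma')$. For $\rho'$ near $\rho$, a \emph{twist} along $\gamma$ replaces $\rho'(\gamma')$ by $\rho'(\gamma')z^n$, where $z$ is in the torus $Z_G(\rho'(\gamma))^\circ$. Twists preserve the value by (\ref{E:Comm}), and so do conjugations. Suppose that their velocity vectors at $\rho$ span $Z^1(\Pi,\fg)$. Then, by the implicit function theorem, a fixed finite succession of these operations reaches every point of a neighborhood $\mathcal{U}$. The same is true of $\st\mathcal{U}$, and we are done.

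The velocity of the twist in the direction $\xi\in\fg^{\rho(\gamma)}$ is, up to a nonzero scalar, Poincar\'e dual to the cycle $\gamma\otimes\xi$ (cf. \cite{Go}). So we must show that a cocycle $u$ with
\begin{equation}\label{E:Coc}
u(\gamma)\in(\Ad\rho(\gamma)-1)\fg\quad\text{for all such }\gamma
\end{equation}
is a coboundary.

Collapse the curve $b_1$, taking the base point on it. We get a closed surface with two points identified, whose fundamental group is $\langle a_1\rangle*\Pi'$, with $\Pi'$ generated by the other handles. Every homotopy class of paths between two distinct points of a surface contains an embedded arc, as one sees by pushing an endpoint. So for each $w\in\Pi'$ there is a simple closed curve $\gamma_w$ that crosses $b_1$ once and has image $a_1w$. The class $b_1\gamma_w$ is also simple and nonseparating. Comparing (\ref{E:Coc}) for these two curves, we find that $u(b_1)$ is orthogonal to $\fg^{\rho(w)}$ under the Killing form whenever $\rho(w)$ is regular semisimple. By Zariski density, $u(b_1)=0$.

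Thus $\psi=(u,\rho)\colon\Pi\to\fg\rtimes G$ factors through $\langle a_1\rangle*\Pi'$. By (\ref{E:Coc}), the set $\psi(a_1)\psi(\Pi')$ is not Zariski-dense. The Zariski closure of $\psi(\Pi')$ maps onto $G$, so it meets the irreducible module $\fg$ trivially. It is therefore a Levi subgroup, and $u$ is a coboundary on all handles but the first. In the same way, $u$ is a coboundary on all handles but the second. These two coboundaries agree on $a_{k+1}$ and $a_{k+2}$, hence coincide.
\end{proof}

Apply the lemma with $k=3d$. Let $O'$ be an open subgroup whose elements are products of $d$ commutators of elements of $O$. Lifting these commutators gives a well-defined homomorphic section $\sigma\colon\st O'\to\tilde G$. Conjugation by a given element of $G(K_v)$ preserves $\sigma$ on the ultrapower of a smaller open subgroup.

Consequently, the preimage of $G(K_v)$ in $\tilde G$ is a topological central extension with discrete kernel. Its commutator subgroup has finite kernel, because the group $H^2(G(K_v),\mathbb{R}/\mathbb{Z})$ of topological central extensions is finite \cite{PRag}. Divide $\tilde G$ by this finite group. Let $\mu\subset G(R)$ be the group of elements infinitely close to $1$. Then $\sigma|_\mu$ extends to a section $\sigma$ over the group $G_{\rm fin}=\mu\rtimes G(K_v)$ of elements with bounded coordinates. We show that the remaining kernel $C'$ is trivial.

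Let $A$ be a maximal $K_v$-split torus, with normalizer $\mathsf{N}$ and relative Weyl group $W$. We recall the following from \cite[\S1]{De}. The root groups $U_\beta(R)$ have canonical equivariant lifts to $\tilde G$. For $1\neq u\in U_\beta(R)$, write $w(u)=u'uu''\in\mathsf{N}(R)$ with $u',u''\in U_{-\beta}(R)$, and let $\tilde w(u)$ be the product of the three lifts. Then $C'$ lies in the group generated by the $\tilde w(u)$.

On $U_\beta(R)\cap G_{\rm fin}$ the canonical lift equals $\sigma$, since every element of this group is a commutator of another one with an element of $A(K_v)$. Let $A^n$ be the group of $n$-th powers in $A(R)$, and $\tilde A$ its preimage. Every element of $Z_G(A)(R)$ is semisimple. So (\ref{E:Comm}) shows that $\tilde A$ is abelian and that $\mathsf{N}(R)$ acts on it through $W$.

Each $u\neq1$ is $A^n$-conjugate to an element $u_0\in G_{\rm fin}\setminus\mu$. For $u_0$ all three factors lie in $G_{\rm fin}$, so $\tilde w(u_0)=\sigma(w(u_0))$. It follows that
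$$
C'\subset[W,\tilde A]\cdot\sigma(\mathsf{N}(R)\cap G_{\rm fin}).
$$
Put $A_0=A^n\cap G_{\rm fin}$ and $B=\tilde A/\sigma(A_0)$. Projecting the last inclusion to $G(R)$, we see that $C'\subset[W,B]$. On the other hand, $B/C'=A^n/A_0$ is a power of $\st\mathbb{Z}/\mathbb{Z}$, which is a $\mathbb{Q}$-vector space. So $H_1(W,B/C')=0$, and $C'$ injects into $B/[W,B]$. Hence $C'=\{1\}$, and Theorem \ref{T:NS} is proved. \qed

\section{Proof of the Main Theorem}\label{S:Proof}

By Margulis's normal subgroup theorem \cite[Ch.~VIII, \S2]{Ma}, $N$ has finite index in $\Gamma$. So (1) follows from Corollary \ref{C:CSP}, and $N=\Gamma\cap\oN$.

Put $X=X_\Gamma(g)$ and $Y=\oN\cap X_\Delta(g)^{2c_2+1}$. We claim that there is $c_4$ such that for every $g$ one can find a set $\Phi\subset\Gamma\cap\oN$, containing $1$, with
\begin{equation}\label{E:Phi}
|\Phi|\leq c_4,\qquad Y\cup\Phi\Phi\subset\Phi X^{c_4}.
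\end{equation}
Otherwise, choose $g_j$ for which this fails with $c_4=j$. Apply Theorem \ref{T:NS} to the element $(g_j)$ of $\st\Gamma$, and let $\Phi$ be a set of representatives for the finite quotient given there. By saturation, (\ref{E:Phi}) holds in the ultrapower with some finite $c_4$. This contradicts \L o\'s's theorem.

Every element $z$ of the normal closure of $g$ in $\Delta$ lies in $\oN\cdot G(\A_{S\cup\cA})$. By Corollary \ref{C:Dense}(2), there is $x\in X_\Delta(g)^{c_2}$ with $zx\in\Gamma\cap\oN=N$. This gives the first inequality of (3).

Now let $y=h_1\cdots h_k\in N$ with $h_j\in X_\Delta(g)$. Choose $x_j\in X_\Delta(g)^{c_2}$ with $h_1\cdots h_jx_j\in N$ and $x_0=x_k=1$. Then $y$ is the product of the $k$ elements $x_{j-1}^{-1}h_jx_j\in Y$. Since $X$ is invariant under conjugation by $\Phi$, (\ref{E:Phi}) gives
$$
y\in\Phi X^{2c_4k}.
$$
This proves (2), with $b(g)$ the largest norm $\|\cdot\|_{\Gamma,g}$ of an element of $\Phi$.

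Finally, suppose that $k=\wid_\Delta(g)$ is finite, and put $r=2c_4k$. Then the Cayley graph of $N$ with respect to $X$ is covered by $c_4$ balls of radius $r$. Each ball contains at most $2r+1$ vertices of a geodesic. Hence $\wid_\Gamma(g)\leq c_4(2r+1)\leq5c_4^2k$. \qed

\section{Groups with an admissible torus}\label{S:Quad}

A group of one of the types listed in Theorem \ref{T:Width} splits over a quadratic extension $L/K$ \cite[Ch.~VI]{PlR}. The intersection of a generic Borel $L$-subgroup with its Galois conjugate is then an admissible torus, because the Dynkin diagram has no symmetries. For the groups in the theorem other than those of type $\textsf{A}_1$, we have $\cA=\varnothing$, and (MP) is known \cite[Ch.~IX]{PlR}, \cite{Gi}. In the anisotropic case this is due to Kneser and Chernousov, whose use of spheres and admissible tori we follow.

Write $x\approx y$ if $x$ and $y$ are infinitely close at every standard valuation, and put $I(G)=\{x\in G(F)\mid x\approx1\}$. By saturation, weak approximation produces $F$-points infinitely close to given local points at all standard valuations at once.

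\begin{prop}\label{P:Inf}
Let $G$ be as in Theorem \ref{T:Width}, and let $\cN$ be a normal subgroup of $G(F)$ containing $G(K)$. Then $I(G)\subset\cN$. In type $\textsf{A}_1$, it suffices that $\cN$ contain one noncentral element of $G(K)$.
\end{prop}

\begin{proof}
We use induction on $\dim G$, for all number fields simultaneously.

\smallskip
\emph{Case 1: type $\textsf{A}_1$.} By Proposition \ref{P:Quat}, $\cN$ is closed for the topology of $G_\cR$. Its closure contains the ultrapower of a neighborhood of $1$, by Lemma \ref{L:Loc1}(1).

\smallskip
\emph{Case 2: spinor groups and type $\textsf{G}_2$.} Let $G$ act on its natural quadratic space, with form $q$; in type $\textsf{G}_2$ this is the space of pure octonions. Choose orthogonal anisotropic $K$-vectors $x,w$ such that $-q(x)$ and $-q(w)$ are nonsquares. The stabilizers $G_x$ and $G_w$ are spinor groups or special unitary groups of ternary hermitian forms. So $I(G_x)$ and $I(G_w)$ lie in $\cN$ by induction. (For $\mathrm{Spin}_4$, use Case 1 over $K$ or over a quadratic extension.) Fix $y_0\in G_w(K)$ such that $x$ and $y_0x$ span a nondegenerate plane.

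Let $y\in I(G)$ and $z=y_0yx$. There is an $F$-vector $z'\approx y_0x$ with $z'\perp w$, $(x,z')=(x,z)$ and $q(z')=q(z)$. Indeed, we must represent a given nonzero value by the form on $\langle x,w\rangle^\perp$. At standard valuations there are solutions infinitely close to the one given by $y_0x$. At the other valuations this form is isotropic, being a $K$-form of dimension $\geq3$. So the Hasse principle and weak approximation apply.

Over an algebraic closure, $G$ is transitive on pairs of vectors with a given nondegenerate Gram matrix, and the stabilizers are semisimple and simply connected. By the Hasse principle and weak approximation for their torsors, there are $h\in y_0I(G_w)$ and $h'\in I(G_x)$ with $hx=z'$ and $h'z'=z$. Then $(h'h)^{-1}y_0y\in I(G_x)$, so $y\in\cN$.

\smallskip
\emph{Case 3: the remaining groups.} Let $T$ be an admissible torus split by $L$, let $\sigma$ generate $\Gal(L/K)$, and let $B_0\supset T$ be a Borel $L$-subgroup. Then $\sigma B_0$ is opposite to $B_0$. Put $\mathfrak{m}=\{\xi\in\st L\mid\xi\approx0\}$. By saturation,
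\begin{equation}\label{E:Scale}
\text{every finite subset of $\mathfrak{m}$ lies in $\eta\mathfrak{m}$ for some nonzero $\eta\in\mathfrak{m}\cap F$.}
\end{equation}
Let $\mathcal{B}$ be the set of Borel subgroups $B={}^kB_0$ with $k\in G(\st L)$, $k\approx1$. We can take $k$ in the unipotent radical of $\sigma B_0$. By (\ref{E:Scale}) and the commutator formula, $k$ is then a product of root elements $u_{-\beta}(\xi)$ with $\beta$ simple and $\xi\in\mathfrak{m}$. So $B$ is joined to $B_0$ by a gallery within $\mathcal{B}$.

We can also choose $k\approx1$ carrying $(B_0,\sigma B_0)$ to $(B,\sigma B)$. This shows that $T_B=B\cap\sigma B$ is an $F$-torus which is the product, over the simple coroots, of copies of the norm one torus $L^1$. It also shows that the simple root subgroups $G_{B,\beta}$ are the norm one groups of quaternion $F$-algebras $(L,b)$, where $b\approx b_0$ and $(L,b_0)$ is the $K$-algebra attached to $G_{B_0,\beta}$. We claim that
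\begin{equation}\label{E:Root}
I(G)\cap G_{B,\beta}(F)\subset\cN\quad\text{for all }B\in\mathcal{B}\text{ and all simple }\beta.
\end{equation}

Suppose first that $I(G)\cap T_B(F)\subset\cN$. Put $H=G_{B,\beta}$. The ramification set of $(L,b)$ is $\cR=\cR_0\cup\cR_1$, where $\cR_0$ is that of $(L,b_0)$ and $\cR_1$ consists of nonstandard valuations. By Proposition \ref{P:Quat}, $\cN\cap H(F)$ is the preimage of its closure in $H_\cR$. This closure is a normal subgroup. It contains the elements of $L^1_{\cR_0}$ infinitely close to $1$, and all of $L^1_{\cR_1}$. By Lemma \ref{L:Loc1}(1) and saturation, it contains all elements of $H_{\cR_0}$ infinitely close to $1$.

It also contains $H_{\cR_1}$. Indeed, at $v\in\cR_1$ the residue characteristic is odd, $L_v$ is an unramified field extension, and the algebra is $L_v+L_vj$ with $j^2=\varpi$ a uniformizer. The coset $L^1_v(p+qj)$ in $H(K_v)$ is determined by the integral element $q/p$. Take $l\in L_v^1$ with $\bar l-l$ a unit, and conjugate it by $p+qj$, where $q$ is integral and $p=\sqrt{1+\varpi q\bar q}$. The resulting ratio is
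$$
pq(\bar l-l)/(p^2l-\varpi q\bar q\,\bar l),
$$
and it takes all integral values by Hensel's lemma. So every element of $H(K_v)$ is a product of two conjugates of elements of $L_v^1$.

We have thus obtained (\ref{E:Root}) for this $B$. The Levi subgroup $T_BH$ is the semidirect product of $H$ and the other coroot tori, so $\cN$ contains its intersection with $I(G)$. This subgroup contains $T_{B'}$ for every $B'\in\mathcal{B}$ that is $\beta$-adjacent to $B$. Our supposition holds for $B_0$ by Case 1, so it propagates along galleries, and (\ref{E:Root}) follows.

Since $G$ is not of type $\textsf{A}_1$, $\textsf{B}_2$ or $\textsf{G}_2$, its diagram has an end node $\alpha$ joined to its neighbor $\beta$ by a simple bond. The fundamental representation of $G_L$ attached to $\alpha$ is conjugate to its dual. So it carries a $G$-invariant hermitian form $f$, which we normalize so that a highest weight vector $e$ is a unit vector. Let $e_\alpha$ be the image of $e$ under a root vector for $-\alpha$; then $e_\alpha\perp e$. For $B={}^kB_0\in\mathcal{B}$, put $W_B=k\langle e,e_\alpha\rangle$. Then $G_{B,\alpha}=\mathrm{SU}(W_B)$, and this group acts simply transitively on the unit vectors of $W_B$. By (\ref{E:Root}), any two unit vectors $\approx e$ in the same plane $W_B$ are in the same orbit of $\cN\cap I(G)$.

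Let $y\in I(G)$, and take a gallery $B_0,\dots,B_r={}^yB_0$ in $\mathcal{B}$. By the Hasse--Minkowski theorem and weak approximation, choose unit vectors $e_i\approx e$ in $W_{B_i}$, with $e_0=e$ and $e_r=ye$. We show that $e_{i-1}$ and $e_i$ are in the same orbit. Their planes coincide unless the step has type $\beta$. In that case both planes lie in a three-dimensional space on which a subgroup of type $\{\alpha,\beta\}$ acts as $\SL_3$. Every plane in this space with a basis $\approx(e,e_\alpha)$ is therefore of the form $W_B$ with $B\in\mathcal{B}$.

By (\ref{E:Scale}), choose $\eta$ with $(e_i-e_{i-1})/\eta\approx0$. Take $p\approx e_\alpha$ in $W_{B_{i-1}}$ orthogonal to $e_{i-1}$, and put $a=f(p,p)$ and
$$
e'=\frac{(1-a\eta^2)e_{i-1}+2\eta p}{1+a\eta^2}.
$$
This is a unit vector $\approx e$ in $W_{B_{i-1}}$. The plane spanned by $e'$ and $e_i$ has the basis $(e_i,(e'-e_i)/(2\eta))\approx(e,e_\alpha)$. So $e_{i-1}$, $e'$ and $e_i$ are in one orbit.

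Modulo $\cN\cap I(G)$, we may now assume that $y$ fixes $e$. Then $y$ lies in the parabolic subgroup stabilizing the line of $e$ and in its Galois conjugate, hence in their common Levi subgroup. Since it fixes $e$, it lies in the derived group $G'$ of that subgroup. The group $G'$ is absolutely almost simple and simply connected, and has an admissible torus. So $y\in I(G')\subset\cN$ by induction.
\end{proof}

\noindent\emph{Proof of Theorem \ref{T:Width}.} Let $g\in\Gamma$ be noncentral. The intersection of the $G(F)$-conjugates of its normal closure in $\st\Delta$ contains a noncentral element of $G(K)$. Outside type $\textsf{A}_1$ it contains $G(K)$, by (MP). So it contains $I(G)$. By saturation, there are $k$, a finite set $V\subset V^K$ and a neighborhood $O$ of $1$ in $G_V$ such that $X_\Delta(g)^k\supset G(K)\cap O$.

By weak approximation and Lemma \ref{L:Loc1}, the closure in $G_V$ of some power $X_\Delta(g)^{k'}$ contains an open subgroup of finite index. (At archimedean $v$, use the connectedness of $G(K_v)$ and the Cartan decomposition.) Hence $X_\Delta(g)^{k+k'}$ contains a subgroup of finite index in $\Delta$, and $\wid_\Delta(g)<\infty$. Theorem \ref{T:Main} now gives the first assertion.

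Finally, a symmetric conjugation-invariant subset of $\Gamma$ containing $1$ is either central, hence finite, or has a power containing a subgroup of finite index. This gives the statements about words and norms. \qed

\end{document}
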